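\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{thm}

\newcommand{\bG}{\mathbb G}
\newcommand{\bA}{\mathbb A}
\newcommand{\bF}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cC}{\mathcal C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\fg}{\mathfrak g}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\gr}{gr}

\begin{document}

\title[Saturation in every characteristic]{Saturation and exponentials for reductive groups in every characteristic}
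\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{20G15, 20G10, 20G05, 17B50}
\keywords{saturation, 1-parameter subgroup, support variety, Steinberg module}

\begin{abstract}
Let $G$ be a connected reductive group over an algebraically closed field of characteristic $p>0$, with no restriction on $p$. We show that each $x\in G$ with $x^p=1$ lies on a canonical 1-parameter subgroup having the same centralizer as $x$. This solves Serre's saturation problem at the bad primes. The tangent vectors of these subgroups give an equivariant homeomorphism from the variety of such elements to the restricted nullcone. Moreover, every infinitesimal 1-parameter subgroup of $G$ extends to $\bG_a$, and the spectrum of the cohomology of the $r$-th Frobenius kernel of $G$ is homeomorphic to the variety of homomorphisms $(\Z/p)^r\to G$. The exponential is singled out by the support variety of the Steinberg module, and the proofs use no case analysis.
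\end{abstract}

\maketitle

\section{Introduction}

Our aim is to solve the saturation problem for a connected reductive group $G$ over an algebraically closed field $k$ of characteristic $p>0$, whatever the value of $p$. The problem goes back to Serre \cite{Se1}. Given $x\in G$ with $x^p=1$, one wants a canonical 1-parameter subgroup $\phi_x:\bG_a\to G$ with $\phi_x(1)=x$. We ask that i.) the choice respect conjugation and rational structures; ii.) it vary continuously with $x$; iii.) commuting elements receive commuting subgroups; and iv.) the tangent vectors identify the variety $\cU_p$ of such elements with the variety $\cN_p$ of $p$-nilpotent elements of $\fg=\Lie(G)$. We treat at the same time a question arising from work of A.~Suslin, E.~Friedlander, and C.~Bendel \cite{SFB1}, \cite{SFB2}. They identified the spectrum of the cohomology of the Frobenius kernel $G_{(r)}$ with the variety $V_r(G)$ of homomorphisms $\bG_{a(r)}\to G$. What are these homomorphisms, and do they extend to $\bG_a$?

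For $GL_n$, both questions are answered by the truncated exponential series. In good characteristic, D.~Testerman placed each element of order $p$ in a subgroup of type $A_1$ \cite{T}, and G.~Seitz used such subgroups to solve the saturation problem \cite{Sei}; see also \cite{M2}. P.~Sobaje constructed Springer isomorphisms compatible with saturation in separably good characteristic \cite{S3}, \cite{S4}. Following \cite{SFB1} and \cite{M1}, he also identified $V_r(G)$ with the variety of commuting $r$-tuples in $\cN_p$ when $p$ is pretty good \cite{S2}. For bad primes there are case-by-case results: the classes and centralizers are tabulated in \cite{LS}, the variety $\cN_p$ is found in \cite{UGA}, overgroups of type $A_1$ in \cite{PST}, and some double centralizers in \cite{Si}. Numerical consequences of our theorems can be compared with those tables. We know of no earlier canonical saturation, nor of an explicit description of $V_r(G)$, which covers all reductive groups at the bad primes.

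Several things go wrong at such primes. The numbers of unipotent classes and of nilpotent orbits need not agree, so one cannot begin with a Springer isomorphism. Centralizers need not be smooth. Finally, no equivariant exponential for $G_2$ in characteristic $2$ takes all commuting pairs in $\cN_p$ to commuting subgroups (Example \ref{G2}), so the description of $V_r(G)$ has to change.

Our method is related to Friedlander's support varieties for rational representations \cite{F1}. Starting from an exponential $B\mapsto\cE_B$, he tests a rational module for freeness over the $p$-nilpotent operators $\sum_s(\cE_{B_s})_*(u_s)$. This treats all Frobenius kernels at once, and only finitely many terms act on a finite dimensional module. In his computation for $GL_2$, the Steinberg module $St$ fails to be free exactly when $B_0=0$. Our construction goes in the opposite direction. Having no exponential, we \emph{define} $\exp_B$ to be the 1-parameter subgroup with tangent vector $B$ such that $St$ is free over none of the operators $(\exp_B)_*(u_s)$, $s\ge1$.

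Theorem \ref{extend} shows that exactly one such subgroup exists, and that the same rule extends every $\bG_{a(r)}\to G$ to $\bG_a$. Theorem \ref{saturation} shows that $B\mapsto\exp_B(1)$ is an equivariant homeomorphism $\cN_p\to\cU_p$, and deduces i.)--iv.). In good characteristic we recover Seitz's saturation (Example \ref{good}). Theorem \ref{kernels} identifies $V_r(G)$, and hence the spectrum of the cohomology of $G_{(r)}$, with the variety of commuting $r$-tuples in $\cU_p$. The last section contains consequences for finite fields and for complete reducibility.

Our homeomorphisms become isomorphisms once the Frobenius morphism is inverted. One cannot ask for isomorphisms of varieties in general, since $PGL_2$ has no Springer isomorphism in characteristic $2$ \cite{S4}.

Throughout, varieties are reduced, possibly reducible, and identified with their $k$-points. Centralizers are taken in $G(k)$, and modules are finite dimensional. We fix a split $\bF_p$-form of $G$ and write $F$ for Frobenius morphisms. Our general reference is \cite{J}.

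\section{1-parameter subgroups}

This section fixes notation and recalls what we need about support varieties. It ends by showing that our questions are insensitive to central isogenies, including inseparable ones.

\begin{defn}
Let $V(G)$ be the set of homomorphisms $\bG_a\to G$, and let $V_r(G)$ be the affine variety of homomorphisms $\bG_{a(r)}\to G$. Set
$$\cN_p=\{B\in\fg: B^{[p]}=0\},\qquad \cU_p=\{x\in G:x^p=1\},$$
and let $\cC_r(G)\subset\cU_p^{\,r}$ be the variety of pairwise commuting $r$-tuples.
\end{defn}

The group algebra of $\bG_a$ is $k[u_0,u_1,\ldots]/(u_s^p)$, where $u_s$ reads off the coefficient of $t^{p^s}$. A 1-parameter subgroup $\psi$ acts on a rational $G$-module $M$ by a series
$$\psi(t)=1+\sum_{j>0}\psi_jt^j,\qquad \psi_j\in\End(M),\quad \psi_{p^s}=\psi_*(u_s),$$
taken modulo $t^{p^r}$ if $\psi\in V_r(G)$. The $\psi_j$ with $j>0$ commute and have $p$-th power zero. The tangent vector $\psi_*(u_0)$ identifies $V_1(G)$ with $\cN_p$.

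By a \emph{cone} we mean an affine $\bG_m$-variety whose coordinate algebra is non-negatively graded, with $k$ in degree $0$. If $M$ is faithful, the entries of the $\psi_j$ are coordinates on $V_r(G)$. Thus rescaling $t$ makes $V_r(G)$ a cone.

\begin{defn}
A map $f:X\to Y$ of affine varieties is a \emph{$p$-morphism} if, for each $h\in k[Y]$, some $(h\circ f)^{p^n}$ lies in $k[X]$. It is a \emph{$p$-isomorphism} if it has an inverse which is also a $p$-morphism.
\end{defn}

Such maps are continuous; compare the continuous algebraic maps of \cite{F2}. Our targets $Y$, and their gradings, are defined over $\bF_p$. Then $F^n\circ f$ is a morphism for large $n$, and we call $f$ \emph{finite} if this morphism is finite. We use two standard facts. A finite bijective $p$-morphism is a $p$-isomorphism. By the graded Nakayama lemma, a $\bG_m$-equivariant $p$-morphism of cones is finite if only the vertex maps to the vertex.

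For an operator $\theta$ on $M$ with $\theta^p=0$, we say that $M$ is \emph{free over $\theta$} if it is a free $k[\theta]/\theta^p$-module. Equivalently, $\theta^{p-1}$ has rank at least $(\dim M)/p$, so this is an open condition on $\theta$. Set
$$V_r(G)_M=\{\psi\in V_r(G): M\text{ is not free over }\psi_*(u_{r-1})\},$$
a closed subcone of $V_r(G)$. The same definitions apply to an infinitesimal group scheme.

For a finite group scheme $\Gamma$, let $H^\bullet(\Gamma,k)$ be its even cohomology (all of its cohomology if $p=2$), with associated variety $|\Gamma|$. Let $|\Gamma|_M\subset|\Gamma|$ be defined by the kernel of $H^\bullet(\Gamma,k)\to\Ext^*_\Gamma(M,M)$.

\begin{thm}[{\cite[1.14]{SFB1}, \cite[5.2, 6.8]{SFB2}}]\label{SFB}
For $\Gamma$ infinitesimal of height $\le r$, there is a finite bijective morphism $V_r(\Gamma)\to|\Gamma|$, natural in $\Gamma$, which carries $V_r(\Gamma)_M$ onto $|\Gamma|_M$.
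\end{thm}

\begin{prop}[{\cite[2.2]{FP1}}]\label{perturb}
Let $a,b,c$ be commuting operators on $M$ with $a^p=b^p=c^p=0$. Then $M$ is free over $a$ if and only if it is free over $a+bc$.
\end{prop}

\begin{prop}\label{cover}
Let $\pi:\widetilde G\to G$ be the simply connected cover of the derived group of $G$. Then $\pi$ induces a bijection $V(\widetilde G)\to V(G)$ and $p$-isomorphisms $V_r(\widetilde G)\to V_r(G)$ and $\cC_r(\widetilde G)\to\cC_r(G)$.
\end{prop}

\begin{proof}
Let $A$ be $\bG_a$ or $\bG_{a(r)}$. A homomorphism $A\to G$ lands in the derived group, since the quotient is a torus. Pulling back $\pi$ gives a central extension $E$ of $A$ by the finite diagonalizable group scheme $Z=\ker\pi$. If $E$ is commutative, it is the product of its multiplicative and unipotent parts \cite[IV.3.1.1]{DG}, and so the homomorphism lifts uniquely. It is therefore enough to show that the commutator pairing $A\times A\to Z$ is trivial. This is clear for $A=\bG_a$, which is reduced and connected.

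Let $A=\bG_{a(r)}$ and $q=p^{r-1}$. Push $E$ out along any character of $Z$. As $A$ is local, the resulting extension by $\bG_m$ is given by a cocycle $f(s,t)$, a unit of $k[s,t]/(s^{pq},t^{pq})$. Its commutator $c(s,t)=f(s,t)/f(t,s)$ is multiplicative in each variable. Viewing $c=1+\sum_{j>0}c_j(s)t^j$ as a rank one representation of $A$, we get $c_j(s)^p=0$, so $s^q$ divides $c-1$. Likewise $t^q$ divides $c-1$.

Suppose $c\neq1$. The part of $c-1$ of lowest total degree is additive in each variable, so it equals $as^qt^q$ with $a\ne0$. Comparing coefficients of $s^qt^q$ in $f(s,t)=c(s,t)f(t,s)$ gives $af(0,0)=0$, a contradiction. Thus $E$ is commutative. The bijective morphism of cones $V_r(\widetilde G)\to V_r(G)$ is finite, hence a $p$-isomorphism.

Finally, $Z(k)$ has order prime to $p$, so each unipotent element of $G$ has a unique unipotent lift. By uniqueness, lifting preserves commutation and the relation $x^p=1$. Since $\pi$ is finite, the last assertion follows.
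\end{proof}

\section{The Steinberg module at 1-parameter subgroups}

In this section we construct the exponential. We first extend an infinitesimal 1-parameter subgroup one Frobenius kernel at a time. We then show that the resulting power series is a polynomial.

Unless we say otherwise, $G$ is now semisimple and simply connected. We fix a closed embedding $G\subset SL(W)$ defined over $\bF_p$. The Steinberg module $St=L((p-1)\rho)$ is simple and projective over $G_{(1)}$ \cite[II.3.15, II.10.2]{J}. In particular, $St$ is free over every non-zero element of $\cN_p$. The group $SL_2$ shows what to expect.

\begin{ex}
For $G=SL_2$, a non-zero nilpotent $B$ acts on $St$ as one Jordan block of size $p$. Let $\psi(t)=1+(a_0t+a_1t^p+\cdots+a_rt^{p^r})B$. Writing $p^r$ as a sum of smaller powers of $p$ takes at least $p$ terms, so $\psi_*(u_r)$ acts on $St$ as $a_rB$. Thus $St$ fails to be free for exactly one value of the last coefficient, namely $a_r=0$.
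\end{ex}

The following property of $St$ is classical; compare \cite[II.10.5]{J}.

\begin{prop}\label{ext}
Let $\Gamma\subset G$ be a finite subgroup scheme containing $G_{(1)}$, and let $\overline\Gamma=\Gamma/G_{(1)}$. Then the composite
$$H^*(\overline\Gamma,k)\to H^*(\Gamma,k)\to\Ext^*_\Gamma(St,St)$$
is an isomorphism of algebras. Consequently $|\Gamma|_{St}\to|\overline\Gamma|$ is an isomorphism.
\end{prop}

\begin{proof}
The module $\End(St)$ is injective over $G_{(1)}$, with invariants $k$. So the Hochschild--Serre spectral sequence collapses and gives the first assertion. It follows that $H^\bullet(\overline\Gamma,k)$ maps isomorphically onto the quotient of $H^\bullet(\Gamma,k)$ by the ideal defining $|\Gamma|_{St}$.
\end{proof}

\begin{prop}\label{step}
For $r\ge1$, restriction to $\bG_{a(r)}$ is a $p$-isomorphism
$$V_{r+1}(G)_{St}\ \to\ V_r(G).$$
\end{prop}

\begin{proof}
The Frobenius morphism identifies $G_{(r+1)}/G_{(1)}$ with $G_{(r)}$. Apply Theorem \ref{SFB} to these two groups, both of height $\le r+1$. By Proposition \ref{ext}, the map $\psi\mapsto F\circ\psi$ is a bijection from $V_{r+1}(G)_{St}$ to $V_{r+1}(G_{(r)})$.

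On $W$ we have
$$(F\circ\psi)(t)=\sum_{j<p^r}\psi_j^{(1)}t^{pj},$$
where $(1)$ raises matrix entries to the $p$-th power. So $F\circ\psi$ and the restriction of $\psi$ to $\bG_{a(r)}$ determine each other, and our map is injective. For any $\chi\in V_r(G)$, the series $\sum_{j<p^r}\chi_j^{(1)}t^{pj}$ is a point of $V_{r+1}(G_{(r)})$, so our map is surjective. A bijective morphism of cones is finite, and the proposition follows.
\end{proof}

Iterating, each $\psi\in V_r(G)$ has a unique compatible system of extensions to the $\bG_{a(n)}$, $n>r$, lying in the varieties $V_n(G)_{St}$. We regard this system as a point
$$\widehat\psi(t)=\sum_{j\geq 0}\widehat\psi_jt^j\ \in\ G(k[[t]]),\qquad \widehat\psi_j\in\End(W).$$
Each map $\psi\mapsto\widehat\psi_j$ is a $p$-morphism. By uniqueness, $\psi\mapsto\widehat\psi$ commutes with conjugation and with rescaling of $t$.

A cocharacter $\lambda:\bG_m\to G$ grades $\fg=\bigoplus\fg(m)$ and each $\End(M)$. We write $\nu(A)$ for the lowest weight occurring in $A$, with $\nu(0)=\infty$.

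\begin{prop}\label{weights}
Let $\psi\in V_r(G)$, let $\lambda$ be a cocharacter, and let $c>0$ be rational. If $\nu(\psi_j)\ge cj$ on $W$ for all $j<p^r$, then $\nu(\widehat\psi_j)\ge cj$ for all $j$.
\end{prop}

\begin{proof}
Write $c=a/b$ with $a,b$ positive integers. For $z\in k^\times$ set
$$\psi^z(t)=\lambda(z^b)\,\psi(z^{-a}t)\,\lambda(z^{-b}).$$
This multiplies the weight $w$ component of $\psi_j$ by $z^{bw-aj}$. By hypothesis, $z\mapsto\psi^z$ extends to a morphism $\bA^1\to V_r(G)$. Hence $z\mapsto(\widehat{\psi^z})_j$ extends to a $p$-morphism on $\bA^1$. By equivariance, its weight $w$ component is $z^{bw-aj}$ times that of $\widehat\psi_j$. This component must therefore vanish when $bw<aj$.
\end{proof}

\begin{thm}\label{extend}
Every $\psi\in V_r(G)$ extends to a unique homomorphism $\widehat\psi:\bG_a\to G$ such that $St$ is free over none of the operators $\widehat\psi_*(u_s)$, $s\ge r$. The map $(\psi,t)\mapsto\widehat\psi(t)$ is a $p$-morphism, and $\psi\mapsto\widehat\psi$ commutes with conjugation and with rescaling of $t$.
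\end{thm}

\begin{proof}
It remains to show that the series $\widehat\psi$ is a polynomial, of degree bounded independently of $\psi$.

Let $I$ be the kernel of $\widehat\psi^*:k[G]\to k[[t]]$, a prime ideal. We have $\widehat\psi(s+t)=\widehat\psi(s)\widehat\psi(t)$, and $k[[s]]\otimes k[[t]]\to k[[s,t]]$ is injective. So $I$ is a Hopf ideal, and it defines a smooth, connected, commutative subgroup $H\subset G$. Now $H$ is the product of a torus and a unipotent group, and no $\bG_{a(n)}$ maps non-trivially to a torus. Hence $\widehat\psi$ factors through the unipotent radical $U$ of some Borel subgroup.

Conjugating, we may assume that this is a fixed Borel subgroup. Let $\lambda$ be a fixed cocharacter which is positive on the roots of $U$. Then $\nu(\psi_j)\ge1$ for $0<j<p^r$, so Proposition \ref{weights} applies with $c=p^{-r}$. Thus $\widehat\psi_j=0$ as soon as $j/p^r$ exceeds the largest weight of $\lambda$ on $\End(W)$.
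\end{proof}

\begin{defn}\label{defexp}
For $B\in\cN_p=V_1(G)$, let $\exp_B:\bG_a\to G$ be the extension given by Theorem \ref{extend}, and set $\eta(B)=\exp_B(1)\in\cU_p$. For an arbitrary connected reductive group, define $\widehat\psi$, $\exp_B$ and $\eta$ by lifting to $\widetilde G$ as in Proposition \ref{cover} and then composing with $\pi$.
\end{defn}

Any connected reductive group is generated by its center and the image of $\widetilde G$. So in all cases
\begin{equation}\label{equiv}
\exp_{\Ad(g)B}(t)=g\exp_B(t)g^{-1},\qquad \exp_{cB}(t)=\exp_B(ct).
\end{equation}

We return to the simply connected case. For a cocharacter $\lambda$ and $m\ge1$, let $U_m$ be generated by the root subgroups of $\lambda$-weight $\ge m$, relative to a maximal torus containing $\lambda$. The coordinates along the roots of weight $m$ give a homomorphism $\gr_m:U_m\to\fg(m)$ with kernel $U_{m+1}$. On every rational module, $x\in U_m$ acts as
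\begin{equation}\label{lead}
1+\gr_m(x)+(\text{terms of weight}>m).
\end{equation}
Conversely, suppose $\nu(x-1)\ge m$ on $W$. Then $\lambda$ contracts $x$ to $1$, so $x\in U_1$. Since $\fg$ acts faithfully on $W$, (\ref{lead}) shows that $x\in U_m$.

\begin{prop}\label{finite}
The exponential has the following properties.
\begin{enumerate}
\item Let $B\in\cN_p$ satisfy $\nu(B)\ge m\ge1$, and let $B_m$ be its component of weight $m$. Then $\exp_B(t)\in U_m$ and $\gr_m(\exp_B(t))=tB_m$.
\item The $p$-morphism $\eta:\cN_p\to\cU_p$ is finite.
\item Each orbit of $G$ in $\cN_p$ is stable under $k^\times$. For each non-zero $B\in\cN_p$, there are $\lambda$ and $m\geq 1$ with $B\in\fg(m)$.
\end{enumerate}
\end{prop}

\begin{proof}
The coefficient of $t^j$ in $\exp_B(t)$ is $B^j/j!$ for $j<p$. By Proposition \ref{weights} with $c=m$, the series $\exp_B(t)$ equals $1+tB$ plus terms of weight $\ge2m$. This proves (1).

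For (2), let $U$ be the unipotent radical of the standard Borel subgroup. Choose $\lambda$ in the split torus with $U=U_1$, and set $Y=\cN_p\cap\Lie(U)$. By (1), $\eta$ restricts to a $\lambda$-equivariant map of cones $Y\to U$ which sends only $0$ to $1$. This restriction is therefore finite. Choose $n$ so that $\eta'=F^n\circ\eta$ is a morphism.

Let $\cB$ be the flag variety. Let $\widetilde Y\subset\cB\times\cN_p$ consist of the pairs in which the second entry lies in the Lie algebra of the unipotent radical of the first. Over an open set $\Omega\subset\cB$ on which $G\to\cB$ has a section $\sigma$, the map $id\times\eta':\widetilde Y\to\cB\times G$ becomes
$$\Omega\times Y\to\Omega\times G,\qquad (b,B)\mapsto\big(b,\ F^n(\sigma(b))\,\eta'(B)\,F^n(\sigma(b))^{-1}\big).$$
This map is finite, so $\widetilde Y\to G$ is proper. The projection $\widetilde Y\to\cN_p$ is onto, because each $\exp_B$ lies in a conjugate of $U$. Hence $\eta'$ is proper. Being affine, it is finite.

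There are finitely many unipotent classes \cite{Lu}, so (2) shows that there are finitely many orbits in $\cN_p$. The divisible group $k^\times$ permutes them, hence fixes each. Thus the stabilizer of the line $kB$ acts on that line through a surjective character. This character is non-trivial on a maximal torus of the stabilizer, which proves (3).
\end{proof}

\section{Saturation of elements of order $p$}

To prove that $\eta$ is bijective, we need a map in the other direction. We obtain one by repeating the argument of Proposition \ref{step}, with $G_{(1)}\rtimes\Z/p$ in place of a Frobenius kernel. Until Theorem \ref{saturation}, $G$ remains semisimple and simply connected.

We require three known results about a finite group scheme $\Gamma$.
\begin{enumerate}
\item[(a)] (Suslin \cite{Su}) A non-nilpotent class in $\Ext^*_\Gamma(M,M)$ remains non-nilpotent on some subgroup scheme $\bG_{a(r)}\times(\Z/p)^s\subset\Gamma_K$, for some field extension $K/k$ and some $r,s\ge0$.
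\item[(b)] (Dade \cite{D}) If $K$ is algebraically closed, a module over $K[a,b]/(a^p,b^p)$ is projective provided that it is free over each non-zero linear combination of $a$ and $b$.
\item[(c)] (Friedlander--Pevtsova \cite[3.6]{FP2}) A $\pi$-point over $k$ is a flat map $k[t]/t^p\to k\Gamma$ which factors through the group algebra of a commutative unipotent subgroup scheme. Suppose that the projectivization of $|\Gamma|_M$ is a single point. Then any two $\pi$-points over which $M$ is not free are equivalent: the same modules are free over both.
\end{enumerate}

If $x\in\cU_p$ fixes $B\in\cN_p$, then $x-1$ and $B$ commute on every rational module. Hence $(x-1-B)^p=0$.

\begin{prop}\label{log}
For each $x\in\cU_p$ there is a unique $B\in\cN_p$ such that $\Ad(x)B=B$ and $St$ is not free over $x-1-B$. We denote it by $\ell(x)$. The map $\ell$ is $G$-equivariant.
\end{prop}

\begin{proof}
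Equivariance follows from uniqueness, and the case $x=1$ is clear. Let $x\ne1$ and $\Gamma=G_{(1)}\rtimes\langle x\rangle\subset G$. By Proposition \ref{ext}, $\Ext^*_\Gamma(St,St)\simeq H^*(\Z/p,k)$, and the projectivization of $|\Gamma|_{St}$ is a single point.

We first prove existence. By (a), there is an algebraically closed extension $K/k$ such that $St_K$ is not projective over some $\bG_{a(r)}\times(\Z/p)^s\subset\Gamma_K$. This subgroup is not contained in $G_{(1),K}$, so $s=1$ and $r\le1$. Its group algebra is generated by $x-1$ and a $p$-nilpotent element $C\in\fg_K$ fixed by $x$, with $C=0$ if $r=0$. If $r=0$, then $St_K$ is not free over $x-1$. If $r=1$, then $St_K$ is free over $C$, so by (b) it is not free over $x-1-cC$ for some $c\in K$. In either case a solution $B$ exists over $K$. The conditions on $B$ are closed and defined over $k$, so a solution exists over $k$.

Now let $B$ and $B'$ be two solutions. The elements $x-1-B$ and $x-1-B'$ define $\pi$-points of $\Gamma$, and these are equivalent by (c). Make the restricted enveloping algebra $N=kG_{(1)}$ into a $\Gamma$-module as follows: $kG_{(1)}$ acts by left multiplication, and
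$$x\cdot n=(xnx^{-1})(1+B).$$
This is well defined because $x$ fixes $B$ and $(1+B)^p=1$. The element $1\in N$ is killed by $x-1-B$, and the augmentation $N\to k$ is a map of $\Gamma$-modules. So $N$ has a trivial summand over $x-1-B$ and is not free.

On the other hand, $x-1-B'$ raises the Poincar\'e--Birkhoff--Witt filtration of $N$ by one step. On $\gr N=S(\fg)/(X^p:X\in\fg)$ it induces the operator
$$(B-B')+B\circ(\Ad(x)-1),$$
where elements of $\fg$ act by multiplication. The operators $B-B'$, $B$ and $\Ad(x)-1$ commute and have $p$-th power zero. If $B\ne B'$, then $\gr N$ is free over $B-B'$, and so it is free over the displayed operator by Proposition \ref{perturb}. The rank of a filtered operator is at least that of its associated graded operator. Hence $N$ is free over $x-1-B'$, contradicting the equivalence. Thus $B=B'$.
\end{proof}

We use $\ell$ only as a tool, and do not assert that it is inverse to $\eta$. What we need is its leading term. The degeneration of $x-1$ to an element of $\fg$ in the next proof is in the spirit of \cite{CLN}.

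\begin{prop}\label{loglead}
Let $\lambda$ be a cocharacter, $m\ge1$, and $x\in\cU_p\cap U_m$. Then
$$\ell(x)=\gr_m(x)+(\text{terms of weight}>m).$$
\end{prop}

\begin{proof}
Suppose not. Then the lowest component $Y\neq0$ of $\gr_m(x)-\ell(x)$ has weight $n\le m$. Let $\theta=x-1-\ell(x)$, acting on $St\oplus W$. By (\ref{lead}), $z^{-n}\lambda(z)\theta\lambda(z)^{-1}$ is a polynomial in $z$ whose value at $0$ is $Y$. Hence $Y^p=0$ on $W$, so that $Y\in\cN_p$. Since freeness is an open condition, $St$ is not free over $Y$. This contradicts the projectivity of $St$ over $G_{(1)}$.
\end{proof}

\begin{thm}\label{saturation}
Let $G$ be any connected reductive group. Then
$$\eta:\cN_p\to\cU_p,\qquad B\mapsto\exp_B(1),$$
is a $G$-equivariant $p$-isomorphism. For $x=\eta(B)$, set $\phi_x=\exp_B$. These 1-parameter subgroups have the following properties.
\begin{enumerate}
\item $\phi_x(1)=x$, and $(x,t)\mapsto\phi_x(t)$ is a $G$-equivariant $p$-morphism.
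\item $C_G(x)=C_G(\phi_x(k))=C_G(B)$. In particular, $\phi_x(k)$ lies in the identity component of the center of $C_G(x)$.
\item If $x,y\in\cU_p$ commute, then $\phi_x$ and $\phi_y$ commute.
\item If $x$ lies in a parabolic subgroup, in its unipotent radical, or in one of its Levi factors, then so does $\phi_x(k)$.
\item If $k$ is the algebraic closure of a perfect field $k_0$ and $G$ is given any $k_0$-form, then $B\mapsto\exp_B$ and $x\mapsto\phi_x$ commute with the Galois group of $k/k_0$.
\end{enumerate}
\end{thm}

\begin{proof}
For the first assertion we may assume that $G$ is semisimple and simply connected, by Proposition \ref{cover}. By Proposition \ref{finite}(2), it suffices to show that $\eta$ is bijective.

\emph{Injectivity.} Let $0\ne B\in\cN_p$, $x=\eta(B)$, and $C=\ell(x)$. Equivariance gives
$$C_G(B)\ \subset\ C_G(x)\ \subset\ C_G(C).$$
By Proposition \ref{finite}(3), choose $\lambda$ with $B\in\fg(m)$, $m\ge1$. Propositions \ref{finite}(1) and \ref{loglead} show that $x\neq1$ and that $C$ is $B$ plus terms of weight $>m$. So $z^{-m}\Ad(\lambda(z))C$ tends to $B$ as $z\to0$. The orbit of $C$ is stable under $k^\times$, so its closure contains $B$. By the displayed inclusions, its dimension is at most that of the orbit of $B$. Hence $B$ and $C$ are conjugate. A closed subgroup cannot be properly contained in one of its conjugates, so $C_G(B)=C_G(x)=C_G(C)$.

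If also $\eta(B')=x$, then $B'\ne0$, and $B'$ too is conjugate to $C$. Write $B'=\Ad(g)B$. Then $g\in C_G(x)=C_G(B)$, so $B'=B$.

\emph{Surjectivity.} Let $x\in\cU_p$ and $Z=C_G(x)$. Let $A$ be the closed subgroup of central elements $y\in Z$ with $y^p=1$, and let $E$ be its identity component. If $B\in\cN_p$ is fixed by $Z$, then $\exp_B(k)$ is centralized by $Z$, and in particular by $x$. It is also connected and of exponent dividing $p$. Therefore
\begin{equation}\label{inE}
\exp_B(k)\subset E\quad\text{for every $B\in\cN_p$ fixed by $Z$.}
\end{equation}

Choose $\lambda$ with $x\in U_1$. We show by descending induction on $m$ that $A\cap U_m\subset E$; for large $m$ the group $U_m$ is trivial. Let $y\in A\cap U_m$. Then $B=\ell(y)$ is fixed by $Z$, so $\exp_B(-1)\in E$. By Propositions \ref{loglead} and \ref{finite}(1), $y\exp_B(-1)$ lies in $A\cap U_{m+1}$. By induction it lies in $E$, and hence so does $y$. In particular $x\in E$.

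The group $E$ is connected, commutative, and of exponent dividing $p$, so it is a product of copies of $\bG_a$ \cite[VII, Prop.~11]{Se2}. Thus $\Lie(E)\subset\cN_p$. Since $Z$ fixes $\Lie(E)$, (\ref{inE}) gives $\eta(\Lie(E))\subset E$. As $\eta$ is finite, this image is closed and has dimension $\dim E$. So it equals $E$, and contains $x$.

\emph{The remaining properties.} Let $G$ be arbitrary again. Property (1) is now immediate. Since $\eta$ is an equivariant bijection, $C_G(x)=C_G(B)$; together with (\ref{equiv}), this gives (2). If $y$ commutes with $x$, then $y$ centralizes $\phi_x(k)$ by (2). So $\phi_x(k)\subset C_G(y)$, which centralizes $\phi_y(k)$. This proves (3).

For (4), a Levi factor is the centralizer of a torus, so (2) applies to it. A parabolic subgroup consists of those $x$ for which $z\mapsto\lambda(z)x\lambda(z)^{-1}$ extends over $z=0$, for a suitable $\lambda$. Its unipotent radical consists of those for which the value at $0$ is $1$. By (1), each of these conditions passes from $x$ to $\phi_x(t)$.

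Finally, the Galois group acts semilinearly on $\widetilde G$ and preserves the isomorphism class of $St$. So (5) follows from the uniqueness in Theorem \ref{extend}.
\end{proof}

\section{Frobenius kernels and commuting elements of order $p$}

In this section $G$ is any connected reductive group. We describe all of its 1-parameter subgroups, and then its support varieties. The process of removing one exponential factor at a time is that of \cite{SFB1} and \cite{S2}. The new ingredient is Theorem \ref{extend}, which lets us carry it out on $\bG_a$ rather than on $\bG_{a(r)}$. For this reason no smoothness of centralizers is needed.

\begin{thm}\label{kernels}
Let $G$ be a connected reductive group.
\begin{enumerate}
\item Every homomorphism $\bG_a\to G$ is uniquely of the form $\prod_{s\ge0}\phi_{x_s}\circ F^s$, where the $x_s\in\cU_p$ commute pairwise and almost all equal $1$.
\item For each $r\ge1$, the map
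$$\cC_r(G)\ \to\ V_r(G),\qquad (x_0,\ldots,x_{r-1})\ \mapsto\ \prod_{s<r}(\phi_{x_s}\circ F^s)\big|_{\bG_{a(r)}},$$
is a $G$-equivariant $p$-isomorphism.
\item The variety $|G_{(r)}|$ is $p$-isomorphic to the variety $\cC_r(G)$ of homomorphisms $(\Z/p)^r\to G$. In particular, $H^\bullet(G_{(r)},k)$ has Krull dimension $\dim\cC_r(G)$.
\end{enumerate}
\end{thm}

\begin{proof}
By Proposition \ref{cover}, we may assume that $G$ is semisimple and simply connected. The products in the statement are homomorphisms by Theorem \ref{saturation}(3).

Let $\psi^0\in V(G)$ have tangent vector $B_0$. An element centralizing $\psi^0(k)$ fixes $B_0$, and so centralizes $\exp_{B_0}(k)$. In particular $\psi^0$ and $\exp_{B_0}$ commute. Thus $\psi^0(t)\exp_{B_0}(-t)$ is a homomorphism with zero tangent vector, and we may write
$$\psi^0=\exp_{B_0}\cdot(\psi^1\circ F),\qquad \psi^1\in V(G).$$
Every element centralizing $\psi^0(k)$ also centralizes $\psi^1(k)$. Repeating, we obtain $\psi^s$ and $B_s$ for all $s$. The group $\exp_{B_s}(k)$ centralizes $\psi^s(k)$, hence all later $\psi^{s'}(k)$ and $\exp_{B_{s'}}(k)$. So the elements $x_s=\eta(B_s)$ commute pairwise.

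To see that the process stops, choose $\lambda$ with $\psi^0(k)\subset U_1$. As $\psi^0$ is a polynomial, there is a rational $c>0$ with $\nu(\psi^0_j)\ge cj$ on $W$ for all $j$. In particular $\nu(B_0)\ge c$. By Proposition \ref{weights}, the coefficients of $\exp_{B_0}$ satisfy the same inequalities as those of $\psi^0$. Therefore $\nu(\psi^1_j)\ge pcj$, and inductively $\nu(\psi^s_j)\ge p^scj$. So $\psi^s$ is trivial for large $s$. This gives the existence in (1). Together with Theorem \ref{extend}, it gives the surjectivity in (2).

Conversely, the restriction of $\prod_s\exp_{B_s}\circ F^s$ to $\bG_{a(r)}$ determines its tangent vector $B_0$. Dividing by $\exp_{B_0}$, it then determines the restriction of $\prod_s\exp_{B_{s+1}}\circ F^s$ to $\bG_{a(r-1)}$. By induction it determines $B_0,\ldots,B_{r-1}$. This gives the uniqueness in (1) and the injectivity in (2).

Use $\eta$ to identify $\cC_r(G)$ with the closed set of those $(B_0,\ldots,B_{r-1})\in\cN_p^{\,r}$ whose exponentials commute pairwise. This set is a cone for the action $B_s\mapsto z^{p^s}B_s$, and the map in (2) is then a bijective $p$-morphism of cones. So it is finite, and hence a $p$-isomorphism. Assertion (3) follows from (2) and Theorem \ref{SFB}.
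\end{proof}

As a consequence, the operators of \cite{F1} compute support varieties for every reductive group. The short argument is Sobaje's \cite[2.3]{S1}.

\begin{cor}
Let $M$ be a rational $G$-module and $(x_0,\ldots,x_{r-1})\in\cC_r(G)$. Let $\psi\in V_r(G)$ correspond to the reversed tuple $(x_{r-1},\ldots,x_0)$. Then $\psi\in V_r(G)_M$ if and only if $M$ is not free over $\sum_{s<r}(\phi_{x_s})_*(u_s)$.
\end{cor}

\begin{proof}
The operator $\psi_*(u_{r-1})$ is the coefficient of $t^{p^{r-1}}$ in $\prod_s\phi_{x_s}(t^{p^{r-1-s}})$. This is the stated sum plus a sum of products, each having at least two factors. All the factors commute and have $p$-th power zero. Now apply Proposition \ref{perturb} repeatedly.
\end{proof}

\section{Examples and consequences}

We first compare our construction with the one known in good characteristic. We then show why Theorem \ref{kernels} is stated in the group rather than in the Lie algebra, and close with some applications.

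\begin{ex}\label{good}
Let $G$ be simple, $p$ good, and $x$ of order $p$. Seitz \cite{Sei} saturates $x$ by a root subgroup $\phi$ of an $A_1$ whose torus $\lambda$ has weights $\le2p-2$ on $\fg$. Thus $\phi(1)=x$ and $\lambda(z)\phi(t)\lambda(z)^{-1}=\phi(z^2t)$. Write $\phi=\prod_s\exp_{B_s}\circ F^s$. The uniqueness in Theorem \ref{kernels}(1) gives $B_s\in\fg(2p^s)$. So $B_s=0$ for $s\ge1$, and $\phi=\phi_x$.
\end{ex}

\begin{ex}\label{G2}
Let $G=G_2$ and $p=2$, with short simple root $\alpha$ and long simple root $\beta$. Consider any family of 1-parameter subgroups $\cE_B$, non-trivial for $B\neq0$, which satisfies (\ref{equiv}). For a root vector $e_\gamma$, the maximal torus normalizes the image of $\cE_{e_\gamma}$ and rescales its parameter by $\gamma$. So this image is the root subgroup of $\gamma$. Now $[e_\alpha,e_{\alpha+\beta}]=\pm2e_{2\alpha+\beta}=0$, whereas the commutator of $x_\alpha(t)$ and $x_{\alpha+\beta}(s)$ is
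$$x_{3\alpha+\beta}(t^2s)\,x_{3\alpha+2\beta}(ts^2).$$
Thus $G$ has no structure of exponential type in the sense of \cite{F1}. Under $\eta$, the variety $\cC_2(G)$ corresponds to a proper subset of the commuting pairs in $\cN_p$.
\end{ex}

\begin{ex}
Let $p=2$. The bijective isogeny $Spin_{2n+1}\to Sp_{2n}$ induces a $p$-isomorphism on $\cC_r(-)$. The map $x\mapsto x-1$ identifies $\cC_r(Sp_{2n})$ with the variety of commuting $r$-tuples of square zero matrices in $\mathfrak{sp}_{2n}$. By Theorem \ref{kernels}, this variety is also $p$-isomorphic to $|G_{(r)}|$ for $G=Spin_{2n+1}$ and $G=SO_{2n+1}$.
\end{ex}

\begin{cor}
Every subgroup scheme of a connected reductive group $G$ which is isomorphic to $\bG_{a(r)}\times(\Z/p)^s$ lies in a closed subgroup isomorphic to some $\bG_a^{\,d}$.
\end{cor}

\begin{proof}
Let $\psi:\bG_{a(r)}\to G$ be the first factor, and let $x_1,\ldots,x_s$ generate the second. Each $x_i$ centralizes $\psi$, and hence $\widehat\psi$. By Theorem \ref{saturation}(2) and (3), the subgroups $\widehat\psi,\phi_{x_1},\ldots,\phi_{x_s}$ commute pairwise. They generate a connected commutative group of exponent dividing $p$, which is a product of copies of $\bG_a$.
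\end{proof}

\begin{cor}
Let $G$ be a connected reductive group over $\bF_q$, where $q$ is any power of $p$. The elements $x\in G(\bF_q)$ with $x^p=1$ are in $G(\bF_q)$-equivariant bijection with the elements $B\in\fg(\bF_q)$ with $B^{[p]}=0$. More generally, the homomorphisms $(\Z/p)^r\to G(\bF_q)$ are in equivariant bijection with the homomorphisms $\bG_{a(r)}\to G$ defined over $\bF_q$.
\end{cor}

\begin{proof}
Take Galois invariants in Theorem \ref{kernels}(2), using Theorem \ref{saturation}(5).
\end{proof}

\begin{remark}
Following \cite{Se3}, call a closed subgroup $H\subset G$ \emph{saturated} if it contains $\phi_x(k)$ for each $x\in H\cap\cU_p$. Let $H^{sat}$ be the smallest saturated subgroup containing $H$. These notions now make sense for every $p$. By Theorem \ref{saturation}(2) and (4), centralizers, parabolic subgroups and Levi factors are saturated. So $H$ and $H^{sat}$ have the same centralizer, and they lie in the same parabolic subgroups and Levi factors. In particular, $H$ is $G$-completely reducible if and only if $H^{sat}$ is.
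\end{remark}

\end{document}
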